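\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\title{Even and two-dimensional Artin-Tits groups\\ satisfy the Farrell-Jones conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{CorollaryB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\FJ}{\mathcal{FJ}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathfrak n}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
The title states two special cases of our main result: an Artin-Tits group satisfies the $K$- and $L$-theoretic Farrell-Jones conjecture as soon as its \emph{3-spherical} parabolic subgroups do. We first show that the conjecture passes from parabolic subgroups to the whole group whenever they are the stabilizers for an action on a CAT(0) complex of dimension at most~2. We then attach such a complex to every non-spherical triple of generators. Its curvature is controlled by means of a Kac-Moody building and of an action of the Artin-Tits group on a polynomial ring.
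\end{abstract}

\section{Introduction}

Let $S$ be a finite set and let $m_{s,t}=m_{t,s}\in\{2,3,\ldots,\infty\}$ be a \emph{label} for each pair of distinct elements of $S$. The \emph{Artin-Tits group} $A$ has generators $\sigma_s$, $s\in S$, and relations
$$\underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{s,t}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{s,t}}\qquad (m_{s,t}<\infty).$$
Killing the squares of the generators gives the \emph{Coxeter group} $W$. We write $g\mapsto\bar g$ for the quotient map and $P$ for its kernel. For $T\subset S$, the \emph{standard parabolic subgroup} $A_T=\langle\sigma_s,\ s\in T\rangle$ is itself an Artin-Tits group, and $A_T\cap A_{T'}=A_{T\cap T'}$ \cite{Lek}; its conjugates are called \emph{parabolic}. We say that $T$ (or $A_T$) is \emph{irreducible} if the pairs with label at least 3 form a connected graph on $T$, \emph{spherical} if $W_T$ is finite, and \emph{3-spherical} if all subsets of $T$ with at most three elements are spherical.

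Artin-Tits groups are expected to share the main properties of non-positively curved groups. Calvez \cite{Calvez}, for instance, proved that the irreducible euclidean ones are acylindrically hyperbolic, by making them act on a locally infinite hyperbolic graph. Preprints by OpenAI have since established the $K(\pi,1)$ conjecture \cite{OAI1} and the parabolic intersection property \cite{OAI3} in general, and have shown that some Artin-Tits groups are not CAT(0) \cite{OAI2}. Here we use locally infinite complexes to study another of these properties, the \emph{Farrell-Jones conjecture}. It describes the algebraic $K$- and $L$-theory of a group ring in terms of the virtually cyclic subgroups. For a torsion-free group, it implies the vanishing of the Whitehead group and of the reduced projective class group, and the Borel conjecture in dimension at least 5 \cite{Lueck}. We always mean the full version, in $K$- and $L$-theory, with coefficients and finite wreath products, and we denote by $\FJ$ the class of groups which satisfy it. The following are the main families of Artin-Tits groups for which the conjecture is known.

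\begin{itemize}
\item Braid groups \cite{BB}, hence also the euclidean types $\widetilde A_n$ and $\widetilde C_n$, which embed in them.
\item Groups of spherical type, and more generally of type FC (every minimal non-spherical subset of $S$ has two elements) \cite{HO,Helly}.
\item Groups which are normally poly-free, among them some even ones \cite{BKW}.
\item Groups with all labels at least 5 \cite{Haettel}, and then with all labels at least 4 \cite{DMS}.
\end{itemize}

Our main result applies to all Artin-Tits groups.

\begin{TheoremA}
An Artin-Tits group belongs to $\FJ$ if and only if its irreducible 3-spherical standard parabolic subgroups do.
\end{TheoremA}

\begin{CorollaryB}
If every minimal non-spherical subset of $S$ has at most three elements, then $A\in\FJ$. This is the case:
\begin{itemize}
\item[(i)] if $A$ is 2-dimensional (no triple is spherical), in particular if all labels are at least 3;
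\item[(ii)] if $A$ is locally reducible (no irreducible triple is spherical);
\item[(iii)] if no label is equal to 3, in particular if $A$ is even (all finite labels are even).
\end{itemize}
\end{CorollaryB}

We do not settle the conjecture for all Artin-Tits groups. Theorem A says nothing new about the irreducible 3-spherical ones, such as the euclidean types $\widetilde D_n$ and $\widetilde E_n$.

Let us describe the proof. Suppose that $A$ acts on a CAT(0) complex of dimension at most 2, with parabolic stabilizers in $\FJ$. The retractions onto parabolic subgroups \cite{GP,CP} allow us to get rid of the stabilizers, up to cyclic groups. The complex is still locally infinite. But in dimension 2 non-positive curvature passes to \emph{all} subcomplexes, and this lets us approximate by CAT(0) groups.

To obtain such a complex from a non-spherical triple $\{a,b,c\}$, we take the cosets of $A_{S\setminus a}$, $A_{S\setminus b}$ and $A_{S\setminus c}$. Barnhill \cite{Barnhill} considered this construction for Coxeter groups; for Artin-Tits groups it is a relative Artin complex in the sense of Huang \cite{Huang}, who studied its 4-cycles. We need lower bounds for the girth of the links, valid in every Artin-Tits group. We get them by mapping the links injectively to a Kac-Moody building. Injectivity comes from an action of $A$ on sequences of unipotent elements. This is a version of the braid group actions on Stokes data \cite{Boalch} and on bosonic extensions of quantum groups \cite{KKOP}. We analyse it by removing the highest ``layer'' with the help of a height function, and we recognize parabolic subgroups by adding a vertex to $S$. Both ideas appear, for a categorical action, in \cite{OAI1,OAI3}; our arguments do not use the results of these papers.

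Section \ref{S:FJ} deals with groups acting on 2-complexes and Section \ref{S:Criterion} derives the criterion for Artin-Tits groups. The polynomial action is built in Section \ref{S:Action} and studied in Section \ref{S:Connected}. The girth bounds occupy Section \ref{S:Girth}, and Section \ref{S:Proofs} concludes.

\section{The Farrell-Jones conjecture and 2-complexes}\label{S:FJ}

We use the conjecture only through the following facts.

\begin{theorem}[The class $\FJ$]\label{T:FJ}
\begin{itemize}
\item[(i)] $\FJ$ contains the groups acting geometrically on finite-dimensional CAT(0) spaces, in particular Coxeter groups {\rm\cite{BL,Wegner}}; the Artin-Tits groups of spherical type {\rm\cite{HO,Helly}}; and the extensions of a free group of any rank by a cyclic group {\rm\cite{BKW}}.
\item[(ii)] {\rm\cite{Lueck}.} $\FJ$ is closed under subgroups, finite products, overgroups of finite index, and directed colimits with arbitrary structure maps.
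\item[(iii)] {\rm\cite{Lueck}.} Let $G\to H$ be a homomorphism with $H\in\FJ$. If the preimage of every trivial or infinite cyclic subgroup of $H$ is in $\FJ$, then $G\in\FJ$.
\end{itemize}
\end{theorem}

\begin{lemma}[Wreath products]\label{L:Wreath}
If $Q\in\FJ$, then the restricted wreath product $Q\wr\Z$ is in $\FJ$.
\end{lemma}
\begin{proof}
Let $G_r$ be the HNN extension of $Q^{\{0,\ldots,r\}}$ whose stable letter shifts $Q^{\{0,\ldots,r-1\}}$ onto $Q^{\{1,\ldots,r\}}$. Then $Q\wr\Z$ is the colimit of the $G_r$. The natural map $G_r\to Q\wr(\Z/(r+1)\Z)$ is injective on the base group, so its kernel is free. Hence $G_r\in\FJ$ by Theorem \ref{T:FJ}.
\end{proof}

\begin{definition}[2-complex]
A \emph{2-complex} is a connected simplicial complex of dimension at most~2, made of euclidean simplices of finitely many shapes, whose vertices are properly colored with three colors. Groups act by color-preserving simplicial isometries. In quotients we allow distinct simplices with the same vertices. Such a complex is locally CAT(0) if and only if no vertex link contains a cycle of length less than $2\pi$ \cite[II.5]{BH}.
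\end{definition}

\begin{lemma}[Approximation]\label{L:Approx}
Let $G$ be a finitely generated group acting on a CAT(0) 2-complex $X$. Then $G$ is a directed colimit of groups $G'$ such that $G'$ acts on a CAT(0) 2-complex $X'$ with finitely many orbits of simplices, there is an equivariant simplicial map $X'\to X$, and $G'\to G$ is injective on stabilizers.
\end{lemma}
\begin{proof}
The complex $X$ is the directed union of its connected $G$-invariant subcomplexes $X_0$ with finitely many orbits of simplices. Each $X_0$ is locally CAT(0), since its links are subgraphs of links of $X$. Let $X'$ be its universal cover and $G'$ the corresponding extension of $G$ by $\pi_1(X_0)$. The group $\pi_1(X_0)$ acts freely on $X'$, and the colimit of these groups is $\pi_1(X)=1$.
\end{proof}

\begin{proposition}[Cyclic stabilizers]\label{P:Cyclic}
Let $G$ act on a CAT(0) 2-complex $X$. Suppose that a normal subgroup $N$ acts freely and that $G/N$ is cyclic. Then $G\in\FJ$.
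\end{proposition}
\begin{proof}
By Theorem \ref{T:FJ}(ii) and Lemma \ref{L:Approx}, we may assume that there are finitely many orbits of simplices. If $G/N$ is finite, then $N$ is a CAT(0) group and we are done. Otherwise $G/N=\langle t\rangle\cong\Z$ acts on the locally CAT(0) complex $Y=N\backslash X$. Passing to a subgroup of finite index, we assume that each simplex of $Y$ is fixed by $t$ or has trivial stabilizer.

\emph{The finite complex $\langle t^n\rangle\backslash Y$ is locally CAT(0) for some $n\geqslant1$.} Only the link $L$ of a fixed vertex needs attention. Consider a cycle of length less than $2\pi$ in $\langle t^n\rangle\backslash L$. If it contains a fixed vertex, it lifts to a cycle of $L$, which is impossible. Otherwise it lifts to a path from some vertex $x$ to $t^{nk}x$, with $k\neq0$, in the subgraph spanned by the non-fixed vertices. This subgraph is locally finite and has finitely many orbits of paths of length less than $2\pi$. So this is also impossible for $n$ large.

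We replace $G$ by the preimage of $\langle t^n\rangle$. Let $M$ be the subgroup generated by the vertex stabilizers. Then $\bar X=M\backslash X$ is simply connected \cite{Armstrong}, so it is the universal cover of $G\backslash X$. Thus $\bar X$ is locally finite and CAT(0), and $G/M$ is a CAT(0) group. By Theorem \ref{T:FJ}, it remains to prove that $M$ is free.

Call a simplex of $X$, or its image in $\bar X$, \emph{singular} if its stabilizer is non-trivial. This stabilizer then maps isomorphically onto $G/N$, and it is the same for all faces of the simplex. In a vertex link of $\bar X$, an arc of length less than $\pi$ with singular endpoints is singular. Indeed, otherwise two of its lifts would have the same endpoints, and would contain a cycle of length less than $2\pi$. So the singular subcomplex of $\bar X$ is locally convex, and its components are contractible. The singular subcomplex $X_{\rm sing}$ of $X$ covers it. Hence each component of $X_{\rm sing}$ is contractible and has infinite cyclic stabilizer in $M$.

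Fix a vertex $o$ of $\bar X$ and enumerate the vertices by increasing distance from $o$. For $v\neq o$, let $L_v$ be the part of the link of $v$ given by the simplices whose last vertex is $v$. By the CAT(0) inequality, $L_v$ lies in the open ball of radius $\pi/2$ around the direction of $o$. So $L_v$ is a forest, and the singular part of each of its components is empty or connected. Root each component at its singular part, or at any vertex if there is none, and match each non-singular edge with its endpoint farther from the root. This matches every non-singular triangle of $\bar X$ with one of its non-singular edges. Taking the vertices $v$ in order, and moving away from the roots in $L_v$, we obtain $\bar X$ by elementary expansions from the subcomplex formed by the singular simplices, the vertices and the unmatched edges.

Non-singular simplices have trivial stabilizer, so these expansions lift to $X$. Hence the union of $X_{\rm sing}$ and of some $M$-invariant graph is contractible. Collapsing each component of $X_{\rm sing}$ to a point, we get a tree on which $M$ acts with trivial edge stabilizers and with trivial or infinite cyclic vertex stabilizers. So $M$ is free.
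\end{proof}

\section{A criterion for Artin-Tits groups}\label{S:Criterion}

\begin{definition}[Deleting walls] See \cite{GP,CP}.
The \emph{Artin groupoid} of $W$ has the chambers of $W$ as objects. It is generated by one arrow from each chamber to each adjacent one, and two minimal galleries with the same endpoints are identified. The group $P$ is its vertex group at the base chamber, and $g\in A$ corresponds to a morphism from the base chamber to its image under $\bar g$.

Let $U$ be a parabolic subgroup of $W$. The walls of $U$ define the chambers of the Coxeter group~$U$. Forgetting the crossings of all other walls sends minimal galleries to minimal galleries. This gives a functor between the Artin groupoids, and a homomorphism $\pi_U$ from $P$ to the pure subgroup of the Artin-Tits group $A(U)$ associated to $U$.
\end{definition}

These functors are equivariant under $W$ and transitive for inclusions of parabolic subgroups. In particular $g(\ker\pi_U)g^{-1}=\ker\pi_{\bar gU\bar g^{-1}}$ for $g\in A$, and $\ker\pi_U\subset\ker\pi_{U'}$ if $U'\subset U$.

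\begin{lemma}\label{L:Walls}
\begin{itemize}
\item[(i)] If $Q$ is a parabolic subgroup of $A$ with image $U$ in $W$, then $\pi_U$ is injective on $P\cap Q$.
\item[(ii)] Let $U'\subset U$ be parabolic subgroups of $W$. Suppose that $g\in\ker\pi_{U'}$ is represented by a gallery which crosses no wall of $U$ except walls of $U'$. Then $g\in\ker\pi_U$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We may assume that $Q$ is standard, and then $\pi_U$ is the identity on $P\cap Q$. (ii) Let $J$ be the set of those standard generators of $U$ which lie in $U'$. For $u\in\langle J\rangle$ and a standard generator $s$ of $U$, we have $usu^{-1}\in U'$ only if $s\in J$. So the image of the gallery stays in the residue of type $J$, and $\pi_U(g)$ lies in the standard parabolic subgroup of type $J$ of $A(U)$. As $\pi_{\langle J\rangle}(g)=1$, we conclude by~(i).
\end{proof}

Call $w\in W$ \emph{non-degenerate} if, in the reflection representation, no quotient of two distinct eigenvalues of $w$ is a root of unity. Every element has a non-degenerate positive power.

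\begin{proposition}\label{P:Quotient}
Let $w\in W$ be trivial, or non-degenerate of infinite order, and let $G$ be the preimage of $\langle w\rangle$ in $A$. Let $U$ be a parabolic subgroup of $W$ with $A(U)\in\FJ$. Put $U_n=w^nUw^{-n}$ and $N=\bigcap_{n\in\Z}\ker\pi_{U_n}$. Then $G/N\in\FJ$.
\end{proposition}
\begin{proof}
The intersection $U_\infty$ of the $U_n$ is a parabolic subgroup of $U$ normalized by $w$. Deleting walls extends $\pi_{U_\infty}$ to a homomorphism from $G$ to the semidirect product of $A(U_\infty)$ with its finite group of graph automorphisms. So $H=G/\ker\pi_{U_\infty}$ embeds in the product of this group with $\langle w\rangle$, and $H\in\FJ$. We apply Theorem \ref{T:FJ}(iii) to $G/N\to H$. Let $B$ be its kernel and put $Q_n=P/\ker\pi_{U_n}\in\FJ$.

A reflection with root $\alpha$ lies in $U_n$ if and only if $w^{-n}\alpha$ is in the span of the roots of $U$. By the Skolem-Mahler-Lech theorem \cite[Chapter 2]{EPSW}, this holds either for finitely many $n$ or for all $n$. A gallery crosses finitely many walls, so Lemma \ref{L:Walls}(ii) shows that $B$ embeds in the \emph{restricted} product $\bigoplus_nQ_n$. In particular $B\in\FJ$.

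Let now $h\in G/N$ have an image of infinite order in $H$, and write $\bar h=w^m$. If $\bar h\neq 1$, conjugation by $h$ induces isomorphisms $Q_n\to Q_{n+m}$. So $B\rtimes\langle h\rangle$ embeds in $(Q_1\times\cdots\times Q_{|m|})\wr\Z$, and Lemma \ref{L:Wreath} applies. If $\bar h=1$, then $B\rtimes\langle h\rangle$ is the directed union of the groups $B_J\rtimes\langle h\rangle$, where $B_J$ consists of the elements supported in a finite set $J\subset\Z$. Each of these groups embeds in $H\times\prod_{n\in J}Q_n$.
\end{proof}

\begin{theorem}[Criterion]\label{T:Criterion}
Suppose that $A$ acts on a CAT(0) 2-complex $X$, and that every vertex stabilizer is a parabolic subgroup belonging to $\FJ$. Then $A\in\FJ$.
\end{theorem}
\begin{proof}
Since $W\in\FJ$, it is enough to treat the groups $G$ of Proposition \ref{P:Quotient}, and even their finitely generated subgroups. So it is enough to treat a group $G'$ which approximates such a subgroup as in Lemma \ref{L:Approx}. The stabilizers in $A$ of the images of the vertices of $X'$ project to finitely many $\langle w\rangle$-conjugacy classes of parabolic subgroups of $W$. Let $N_1,\ldots,N_r$ be the corresponding subgroups from Proposition \ref{P:Quotient}. Then $\prod_jG/N_j\in\FJ$. By Lemma \ref{L:Walls}(i), the kernel of $G'\to\prod_jG/N_j$ acts freely on $X'$. The preimage of each cyclic subgroup is therefore in $\FJ$ by Proposition \ref{P:Cyclic}.
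\end{proof}

\section{A polynomial action}\label{S:Action}

\subsection{Unfolding}
Put $b_{s,t}=2\cos(\pi/m_{s,t})$. Let $V=\bigoplus_s\R\alpha_s$ be the reflection representation of $W$. The coroots $\alpha_s^\vee\in V^*$ satisfy $\pair{\alpha_s^\vee}{\alpha_s}=2$ and $\pair{\alpha_s^\vee}{\alpha_t}=-b_{s,t}$ for $t\neq s$. The \emph{fundamental chamber} is $C=\{x\in V^*,\ \pair{x}{\alpha_s}\geqslant0\ \forall s\}$; the \emph{Tits cone} $WC$ is convex. For $w\in W$, the lift to $A$ of a reduced word is denoted by $\sigma_w$. We refer to \cite{AB} for Coxeter groups and buildings, and to \cite{Kac} for Kac-Moody algebras.

\begin{definition}[Unfolding] Compare \cite{Crisp,HL}.
For each pair $e=\{s,t\}$, let $B_e$ be the adjacency matrix of a path with $m_{s,t}-1$ vertices, or the $1\times1$ matrix $(2)$ if $m_{s,t}=\infty$. Let $\Xi_e$ be its index set and $p_e$ a positive eigenvector for the eigenvalue $b_{s,t}$. Put $\Xi=\prod_e\Xi_e$, $I=S\times\Xi$ and $I_s=\{s\}\times\Xi$. For $i=(s,\xi)$ and $j=(t,\xi')$, put $n_{ij}=B_e(\xi_e,\xi'_e)$ if $s\neq t$ and $\xi,\xi'$ agree outside $e=\{s,t\}$, and $n_{ij}=0$ otherwise. With $p_i=\prod_ep_e(\xi_e)$, we have
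\begin{equation}\label{E:Perron}
\sum_{i\in I_s}p_in_{ij}=b_{s,t}\,p_j\qquad(j\in I_t,\ t\neq s).
\end{equation}
Let $\mathfrak g$ be the rational Kac-Moody algebra with Cartan matrix $(2\delta_{ij}-n_{ij})$, generators $e_i,f_i$, simple roots $\alpha_i$ and Weyl group $\widetilde W$. We send its root lattice to $V$ by $\alpha_i\mapsto p_i\alpha_s$ for $i\in I_s$. Elements of $V^*$ are evaluated on the root lattice through this map.
\end{definition}

By (\ref{E:Perron}), $\alpha_s^\vee$ is evaluated as $\sum_{i\in I_s}p_i\alpha_i^\vee$, and the map intertwines the product of the commuting reflections $s_i$, $i\in I_s$, with $s$. It also preserves the sign of roots. So reduced words of $W$ unfold to reduced words of $\widetilde W$. Moreover, both sides of a braid relation unfold to the longest element of $\widetilde W_{I_s\cup I_t}$, since they make all its positive roots negative.

\subsection{The action}
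Let $\n$ be the positive part of $\mathfrak g$ and $N$ the associated pro-unipotent group; write $x_i(\tau)=\exp(\tau e_i)$. The ring $\mathbb Q[N]$ is a polynomial ring, graded by the non-negative combinations of the $\alpha_i$. For $w\in\widetilde W$, let $N_w$ and $N^w$ be the subgroups corresponding to the positive roots $\beta$ with $w\beta<0$ and $w\beta>0$, respectively. Multiplication, in either order, identifies the scheme $N_w\times N^w$ with $N$. We write $N^i=N^{s_i}$.

The automorphisms $\dot s_i=\exp(\operatorname{ad}e_i)\exp(-\operatorname{ad}f_i)\exp(\operatorname{ad}e_i)$ satisfy the braid relations, so they define automorphisms $\dot w$. These commute with the Chevalley involution $\theta$. We have $\dot w(N^w)=N^{w^{-1}}$, $\theta\dot w(N_w)=N_{w^{-1}}$ and $\theta\dot s_i(e_i)=e_i$.

\begin{definition}[Layers]
Let $R$ be the ring of polynomial functions of a sequence $u=(u_k)_{k\in\Z}$ in $N$. We call $u_k$ the $k$-th \emph{layer}. Let $R_{\leqslant K}$ be the subring of functions which depend only on the layers $k\leqslant K$. For $w\in\widetilde W$, write $u_k=v_kq_k$ with $v_k\in N_w$ and $q_k\in N^w$, and define an automorphism $\Sigma_w$ of $N^\Z$ by
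$$\Sigma_w(u)_k=\dot w(q_k)\cdot\theta\dot w(v_{k+1}).$$
We put $\sigma_w\varphi=\varphi\circ\Sigma_w^{-1}$ for $\varphi\in R$, and $\sigma_i=\sigma_{s_i}$.
\end{definition}

In particular, if $u_k=x_i(\chi_{i,k})q_k$ with $q_k\in N^i$, then $\Sigma_{s_i}(u)_k=\dot s_i(q_k)x_i(\chi_{i,k+1})$. Here $\chi_{i,k}\in R$ is a character of the $k$-th layer. We have $\sigma_i\chi_{i,k}=\chi_{i,k-1}$, and $\sigma_j\chi_{i,k}=\chi_{i,k}$ if $j\neq i$ and $n_{ij}=0$.

\begin{lemma}
The formula $\sigma_s=\prod_{i\in I_s}\sigma_i$ defines an action of $A$ on $R$.
\end{lemma}
\begin{proof}
It suffices to check that $\Sigma_{w'}\Sigma_w=\Sigma_{w'w}$ when $\ell(w'w)=\ell(w')+\ell(w)$. Write $u_k=v_kv'_kq_k$ with $v_k\in N_w$, $\dot w(v'_k)\in N_{w'}$ and $q_k\in N^{w'w}$. Then $\Sigma_w(u)_k$ is the product of $\dot w(v_k')\in N_{w'}$ and of $\dot w(q_k)\,\theta\dot w(v_{k+1})\in N^{w'}$. Applying $\Sigma_{w'}$ gives $\dot w'\dot w(q_k)\cdot\theta\dot w'\dot w(v_{k+1}v'_{k+1})$, as required.
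\end{proof}

From now on an integer $K$ is fixed. The \emph{degree} refers to the grading of $R$ by the $K$-th layer. We denote by $\partial_i$ and $\partial'_i$ the derivations of left and right translation of $u_K$ by $x_i(\tau)$. They lower the degree by $\alpha_i$, and each $\partial_i$ commutes with each $\partial'_j$. The following is read off the definition of $\Sigma_w$.

\begin{lemma}\label{L:Up}
For $w\in\widetilde W$, the ring $\sigma_w(R_{\leqslant K})$ consists of those elements of $R_{\leqslant K}$ which are invariant under right translation of $u_K$ by $N_{w^{-1}}$. Hence $\sigma_s(R_{\leqslant K})$ is the common kernel in $R_{\leqslant K}$ of the $\partial_i'$, $i\in I_s$. If $m_{s,t}<\infty$ and $w$ is the longest element of $W_{\{s,t\}}$, then $\sigma_s(R_{\leqslant K})\cap\sigma_t(R_{\leqslant K})=\sigma_w(R_{\leqslant K})$.
\end{lemma}

The kernel of $\partial'_i$ in $\mathbb Q[N]$ is $\mathbb Q[N^i]$. This is an integrable module for the copy of $\mathfrak{sl}_2$ generated by $e_i$ and $f_i$. In it, $\partial_i$ is the raising operator up to sign, and the degree $\mu$ has weight $-\pair{\alpha_i^\vee}{\mu}$. Hence:
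\begin{equation}\label{E:sl2}
\text{if $\varphi\neq0$ has degree $\mu$, $\partial'_i\varphi=0$ and $n=\pair{\alpha_i^\vee}{\mu}>0$, then $\partial_i^n\varphi\neq0$.}
\end{equation}

\subsection{Convex functions}
\begin{definition}[Polytope]
For $0\neq\varphi\in R_{\leqslant K}$, let $\Pol(\varphi)$ be the finite set of degrees which occur in the functions $\partial_{i_1}\cdots\partial_{i_n}\varphi$, $n\geqslant0$. Equivalently, these are the degrees in $u$ which occur in $\varphi(\ldots,u_{K-1},vu)$. For a real linear form $x$ on the root lattice, put $y_\varphi(x)=\max\{\pair{x}{\mu},\ \mu\in\Pol(\varphi)\}$.
\end{definition}

The function $y_\varphi$ is convex. It is non-negative on $C$, and it vanishes at an interior point of $C$ if and only if $\varphi\in R_{\leqslant K-1}$.

\begin{lemma}[Folding]\label{L:Fold}
Let $0\neq\varphi\in R_{\leqslant K}$ and $x\in V^*$ with $\pair{x}{\alpha_s}\geqslant0$. Then
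$$y_{\sigma_s\varphi}(x)=y_\varphi(sx)\qquad\text{and}\qquad y_{\sigma_s\varphi}(sx)\geqslant y_{\sigma_s\varphi}(x).$$
\end{lemma}
\begin{proof}
The roots $\alpha_i$, $i\in I_s$, are orthogonal and $x$ is non-negative on each of them, so we may treat one index $i$ at a time. Put $\varphi'=\sigma_i\varphi$. We display only the $K$-th layer, and the letter $q$ stands for variables in $N^i$. Let $E$ be the set of degrees in $q$ of $\varphi(x_i(\tau)q_1q)$. Writing $u=x_i(\tau')q$, we see that $E\subset\Pol(\varphi)\subset E+\mathbb N\alpha_i$.

The function $\varphi'(q)$ is obtained from $\varphi(x_i(\tau)\dot s_i^{-1}(q))$ by an invertible change of the variables $\tau$ and $u_k$, $k<K$. So the degrees in $q$ of $\varphi'(q_1q)$ form the set $s_iE$. As $\partial_i'\varphi'=0$, we have $\varphi'(q_1x_i(\tau)qx_i(\tau'))=\varphi'(q_1\cdot x_i(\tau)qx_i(-\tau))$, whence $s_iE\subset\Pol(\varphi')\subset s_iE-\mathbb N\alpha_i$. Therefore $y_{\varphi'}(x)$ and $y_\varphi(s_ix)$ are both equal to the maximum of $x$ on $s_iE$.

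For the inequality, let $\mu\in\Pol(\varphi')$ with $\pair{x}{\mu}=y_{\varphi'}(x)$. If $\pair{\alpha_i^\vee}{\mu}\leqslant0$, then $\pair{s_ix}{\mu}\geqslant\pair{x}{\mu}$. Otherwise $s_i\mu\in\Pol(\varphi')$ by (\ref{E:sl2}), and $\pair{s_ix}{s_i\mu}=\pair{x}{\mu}$.
\end{proof}

By induction on the length of $w\in W$, we obtain
\begin{equation}\label{E:Apartment}
y_{\sigma_w\varphi}(x)=y_\varphi(w^{-1}x)\qquad(x\in C).
\end{equation}
In particular $y_\varphi\geqslant0$ on the Tits cone. The next lemma will rule out one degenerate situation.

\begin{lemma}[Flat directions]\label{L:Flat}
Let $m_{s,t}\geqslant3$, $n\geqslant1$ and $0\neq\varphi\in\sigma_s^n\sigma_t(R_{\leqslant K})$. Let $z\in C$ be fixed by $s$ and $t$. If $y_\varphi(z+\varepsilon\alpha_s^\vee)$ is constant for $\varepsilon$ near $0$, then $y_\varphi(z+\varepsilon\alpha_t^\vee)\leqslant y_\varphi(z)$ for small $\varepsilon>0$.
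\end{lemma}
\begin{proof}
Let $\varphi_z$ be the sum of the homogeneous components of $\varphi$ whose degree $\mu$ satisfies $\pair{z}{\mu}=y_\varphi(z)$. Let $M$ be the smallest graded space which contains $\varphi_z$ and is stable under the $\partial_l$ with $\pair{z}{\alpha_l}=0$. The degrees of $M$ are the elements of $\Pol(\varphi)$ where $z$ is maximal, so by hypothesis $\alpha_s^\vee$ vanishes on them. For $l\in I_s\cup I_t$ we have $\pair{\alpha_s^\vee}{\alpha_l}\neq0$, so $\partial_l$ kills $M$. It is enough to show that $\partial'_j\varphi_z=0$ for all $j\in I_t$. Indeed, $\partial'_j$ then kills $M$, and (\ref{E:sl2}) shows that $\alpha_t^\vee$ is non-positive on the degrees of $M$.

For $i\in I_s$, both $\partial_i$ and $\partial'_i$ kill $\varphi_z$. By (\ref{E:sl2}), each $\alpha_i^\vee$ is non-positive on the degrees of $\varphi_z$, hence zero, since $\sum p_i\alpha_i^\vee$ is. So $\varphi_z\in R_{\leqslant K-1}\otimes\mathcal I$, where $\mathcal I$ is the graded space of functions of $u_K$ which are killed by $\partial'_i$ and are $\mathfrak{sl}_2$-invariant, for all $i\in I_s$. Note that $\sigma_s$ fixes each element of $\mathcal I$.

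Fix $j\in I_t$ and a homogeneous basis $(\psi_\lambda)$ of $\mathcal I$ which contains a basis of $\mathcal I\cap\ker\partial'_j$. Write $\varphi_z=\sum c_\lambda\psi_\lambda$. Then $\sigma_s^{-n}\varphi_z=\sum c'_\lambda\psi_\lambda$, where $c'_\lambda=\sigma_s^{-n}c_\lambda$ is a polynomial over $R_{\leqslant K-1}$ in the $\chi_{i,k}$, $i\in I_s$, $k\geqslant K$. The automorphism $\sigma_s$ preserves the grading of $R$ by $\pair{z}{\mu}$, and so does $\partial'_j$. Since $\partial_j'$ kills $\sigma_s^{-n}\varphi$, it kills $\sigma_s^{-n}\varphi_z$; that is, $\sum c'_\lambda\,\partial'_j\psi_\lambda=0$. Expand the $c'_\lambda$ in the variables $\chi_{i,K}$. The degree $\mu$ of $\prod_i\chi_{i,K}^{r_i}\cdot\partial'_j\psi_\lambda$ satisfies $\pair{\alpha_i^\vee}{\mu}=2r_i+n_{ij}$, so terms with different exponents cannot cancel. Hence $c'_\lambda=0$, and so $c_\lambda=0$, whenever $\partial'_j\psi_\lambda\neq0$.
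\end{proof}

\section{A connectivity theorem}\label{S:Connected}

We view $A$ as a graph with edges $\{g,\sigma_sg\}$, and we say that $g$ is \emph{above} $\sigma_sg$. Subsets of $A$ are viewed as induced subgraphs.

\begin{theorem}[Connectivity]\label{T:Connected}
For $0\neq F\in R$ and $K\in\Z$, the set $\mathcal U_K=\{g\in A,\ gF\in R_{\leqslant K}\}$ is connected or empty.
\end{theorem}

Every path in $A$ lies in some $\mathcal U_K$. So it is enough to show that two elements of $\mathcal U_{K-1}$ which are joined in $\mathcal U=\mathcal U_K$ are joined in $\mathcal U_{K-1}$. By Lemma \ref{L:Up}, we have $\sigma_s\,\mathcal U\subset\mathcal U$.

\begin{lemma}[Upper bounds]\label{L:Directed}
Let $T$ be spherical, with positive monoid $A_T^+$. If $g$ and $g'$ are joined in $\mathcal U$ by edges with types in $T$, then $g,g'\in A_T^+h$ for some $h\in\mathcal U$.
\end{lemma}
\begin{proof}
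The monoid $A_T^+$ is cancellative and has least common right multiples $a\vee b$ \cite{BS}. We claim that $a\,\mathcal U\cap b\,\mathcal U\subset(a\vee b)\,\mathcal U$; the lemma follows by induction along the path. We argue by induction on the length of $a\vee b$. Let $\sigma_s$ and $\sigma_t$ be first letters of $a$ and $b$, put $\Delta=\sigma_s\vee\sigma_t$, and let $g\in a\,\mathcal U\cap b\,\mathcal U$. By Lemma \ref{L:Up}, $g\in\Delta\,\mathcal U$. The induction hypothesis applied to $\sigma_s^{-1}g$ gives $g\in(a\vee\Delta)\,\mathcal U$. Applied then to $\sigma_t^{-1}g$, it gives $g\in(a\vee b)\,\mathcal U$.
\end{proof}

\subsection{The height}
For each irreducible non-spherical $J\subset S$, the Perron-Frobenius theorem gives a combination $\delta_J$ of the $\alpha_s$, $s\in J$, with positive coefficients, such that $\pair{\alpha_s^\vee}{\delta_J}\leqslant0$ for all $s\in S$. Then $w\delta_J-\delta_J$ has non-negative coefficients for all $w\in W$. Put
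$$\Omega=\{x\in WC,\ \pair{x}{w\delta_J}\geqslant1\text{ for all $w$ and $J$}\}.$$
This set is convex and $W$-invariant, and $\Omega\cap C$ is the non-empty polyhedron defined in $C$ by the inequalities with $w=1$. Every $p\in\Omega$ has a finite stabilizer $W_p$.

\begin{definition}[Height]
For $g\in\mathcal U$, put $f_g(x)=y_{gF}(\bar gx)$ and $\nu(g)=\inf_\Omega f_g$. For an edge $e=\{g,\sigma_sg\}$ of $\mathcal U$, put $H_e=\{x\in V^*,\ \pair{\bar gx}{\alpha_s}\leqslant0\}$, and let $r_e\in W$ be the reflection in the wall bounding $H_e$.
\end{definition}

Lemma \ref{L:Fold} now reads
\begin{equation}\label{E:Fold}
f_{\sigma_sg}(x)=f_g(x)\leqslant f_{\sigma_sg}(r_ex)\qquad(x\in H_e).
\end{equation}
In particular $\nu(g)\leqslant\nu(\sigma_sg)$.

The number $\min_{\Omega\cap C}y_\varphi$ is a monotone function of the finite set $\Pol(\varphi)\subset\mathbb N^I$, where $E\leqslant E'$ means that each element of $E$ is dominated by an element of $E'$. By Higman's lemma \cite{Higman}, this is a well-quasi-order, so these numbers form a well-ordered set. By (\ref{E:Apartment}), $\nu(g)$ is an infimum of such numbers. Hence it is attained, and \emph{the values of $\nu$ form a well-ordered set}.

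\begin{definition}[Gates]
For $p\in\Omega$, let $\mathcal U(p)$ be the graph with vertex set $\mathcal U$ and with the edges $e$ such that $p\in H_e$. For $g\in\mathcal U$, let $w$ be the shortest element with $w\bar gp\in C$. The \emph{gate} of $g$ is $g_p=\sigma_wg$. We denote by $T(p)$ the spherical set of those $s\in S$ which fix $w\bar gp$.
\end{definition}

By (\ref{E:Fold}), $f_g(p)$ is constant on the components of $\mathcal U(p)$. Along the path from $g$ to $g_p$ given by a reduced word for $w$, the point $p$ is interior to each $H_e$, so the function does not change near~$p$. Consider an edge $e=\{g,\sigma_sg\}$ of $\mathcal U(p)$. If $p$ is interior to $H_e$, both ends have the same gate. Otherwise $ws=s'w$ with $s'\in T(p)$, this element is longer than $w$, and $(\sigma_sg)_p=\sigma_{s'}g_p$. So the gates of a component of $\mathcal U(p)$ are joined in $\mathcal U$ by edges with types in $T(p)$.

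\subsection{Lowering a path}
Fix $c>0$ and put $\mathcal U^{<}=\{g\in\mathcal U,\ \nu(g)<c\}$. For $g\in\mathcal U$, consider the convex set $Y_g=\{p\in\Omega,\ f_g(p)\leqslant c\}$.

\begin{claim}\label{C:One}
Let $p\in Y_g$. The elements of $\mathcal U^<$ which are joined to $g$ in $\mathcal U(p)$ lie in a single component of $\mathcal U^<$. If there is such an element, then $\nu(b^{-1}g_p)<c$ for some $b\in A_{T(p)}^+$ with $b^{-1}g_p\in\mathcal U$.
\end{claim}
\begin{proof}
Let $h$ be such an element. By convexity, $f_h$ takes values less than $c$ at points of $\Omega$ arbitrarily close to $p$. So the path from $h$ to $h_p$ lies in $\mathcal U^<$. Any two gates of the component have a common upper bound by Lemma \ref{L:Directed}, and $\nu$ does not increase when going up. Both assertions follow.
\end{proof}

We denote this component of $\mathcal U^<$ by $\Lambda(g,p)$, and we put $\Lambda(g,p)=\emptyset$ if there is no such element.

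\begin{claim}\label{C:Two}
$\Lambda(g,p)$ does not depend on $p\in Y_g$.
\end{claim}
\begin{proof}
This is clear if $\nu(g)<c$, so assume $\nu(g)=c$. We show by induction on the order of $W_p$, for all $g$ at once, that $\Lambda(g,\cdot)$ is constant near $p$. Let $B$ be a convex open $W_p$-invariant neighborhood of $p$ which meets only the walls through $p$. Let $Z$ be the fixed subspace of $W_p$. For $q\in B\cap Y_g$, the graph $\mathcal U(q)$ is contained in $\mathcal U(p)$, with equality if $q\in Z$. So $\Lambda(g,q)$ is either $\Lambda(g,p)$ or empty. We assume that $\Lambda(g,p)\neq\emptyset$ and $q\notin Z$, and we show that $\Lambda(g,q)\neq\emptyset$.

Replacing $g$ by $g_p$ changes neither the function on $B$ nor $\Lambda(g,q)$, so we assume $g=g_p$. We use a second induction, on the length of the element $b$ from Claim \ref{C:One}. There is nothing to prove if $\nu(g)<c$, so $b\neq1$. To lighten the notation, we translate $V^*$ by $\bar g$; thus $p\in C$ and $f_g=y_{gF}$.

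Let $\sigma_s$ be a left divisor of $b$ and $e=\{\sigma_s^{-1}g,g\}$. If $q\in H_e$, then $\Lambda(g,q)=\Lambda(\sigma_s^{-1}g,q)$, which is not empty by the second induction. Otherwise $sq\in Y_g\cap B\cap H_e$ by (\ref{E:Fold}), and $\Lambda(g,sq)\neq\emptyset$ for the same reason. By the first induction, we are done if $q$ and $sq$ can be joined in $(Y_g\cap B)\setminus Z$. This can be done with at most two segments, unless
\begin{equation}\label{E:Bad}
Y_g\cap B\subset Z+\R\alpha_s^\vee.
\end{equation}
So we may assume that $q\notin H_e$ and that (\ref{E:Bad}) holds, for every left divisor $\sigma_s$ of $b$. As $q\notin Z$, there is then only one such $s$. Hence either $b=\sigma_s^n$, or $b$ begins with $\sigma_s^n\sigma_t$ where $n\geqslant1$ and $m_{s,t}\geqslant3$. We show that both cases are impossible.

In the first case, $sq$ is a minimum of $f_g$ on $\Omega$ which is interior to $H_e$. By (\ref{E:Fold}), it is a local, hence a global, minimum of $f_{\sigma_s^{-1}g}$. So $\nu(\sigma_s^{-1}g)=c$, and this value is attained off the wall of $s$. Repeating the argument gives $\nu(\sigma_s^{-n}g)=c$, contrary to the choice of $b$.

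In the second case, write $\{q,sq\}=\{z\pm\tau\alpha_s^\vee\}$ with $z\in Z$ and $\tau>0$. Then $z\in C\cap B$, and $f_g$ is equal to $c$ on the segment $[q,sq]$. The midpoint of $t(z+\tau\alpha_s^\vee)$ and $z-\tau\alpha_s^\vee$ is $z+\frac12\tau b_{s,t}\alpha_t^\vee$, so $z+\varepsilon\alpha_t^\vee\in\Omega$ for small $\varepsilon>0$. By Lemma \ref{L:Flat}, this point lies in $Y_g$. This contradicts (\ref{E:Bad}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Connected}]
Let $g,g'\in\mathcal U_{K-1}$ be joined in $\mathcal U$; note that $\nu(g)=\nu(g')=0$. Choose a path between them for which the maximum $c$ of $\nu$ is least, and suppose that $c>0$. For each edge $e=\{h,\sigma_sh\}$ of the path, (\ref{E:Fold}) provides a point $p\in H_e\cap Y_h\cap Y_{\sigma_sh}$, and $\Lambda(h,p)=\Lambda(\sigma_sh,p)$. By Claim \ref{C:Two}, $\Lambda$ is constant along the path. So $g$ and $g'$ are joined in $\mathcal U^<$, a contradiction. Hence $\nu=0$ on the path.

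For $h$ on the path, put $\mathcal Z(h)=\{w\in W,\ \sigma_wh\in\mathcal U_{K-1}\}$. By (\ref{E:Apartment}), these are the $w$ such that $y_{hF}$ vanishes on $w^{-1}C$, or equivalently at one interior point of $w^{-1}C$.

This set is not empty. Indeed, let $f_h(p)=0$ with $p\in\Omega$, and write $h_p=\sigma_wh$ and $T=T(p)$. Then $\Pol(h_pF)$ involves only the $\alpha_i$ with $i\in\bigcup_{s\in T}I_s$. So $w_Tw\in\mathcal Z(h)$, where $w_T$ is the longest element of~$W_T$.

The zero set of $y_{hF}$ in the Tits cone is convex, so the chambers which it contains are connected by galleries. Thus the elements $\sigma_wh$, $w\in\mathcal Z(h)$, lie in a single component of $\mathcal U_{K-1}$. For an edge $\{h,\sigma_sh\}$ of the path, Lemma \ref{L:Fold} allows us to choose $w\in\mathcal Z(\sigma_sh)$ with $\ell(ws)>\ell(w)$. Then $\sigma_w\sigma_sh=\sigma_{ws}h$, so both ends give the same component. This component contains $g$ and $g'$.
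\end{proof}

\section{Short cycles}\label{S:Girth}

\begin{definition}[Coset graph]
For distinct $a,b\in S$, put $A_0=A_{S\setminus\{a,b\}}$. The vertices of the bipartite graph $\Gamma_{a,b}(A)$ are the cosets $gA_{S\setminus a}$, of \emph{type} $a$, and $gA_{S\setminus b}$, of \emph{type} $b$. Its edges are the cosets $gA_0$, and $gA_0$ joins $gA_{S\setminus a}$ to $gA_{S\setminus b}$.
\end{definition}

This graph is simplicial. If $m_{a,b}=\infty$, it is the Bass-Serre tree of $A=A_{S\setminus a}*_{A_0}A_{S\setminus b}$.

\begin{theorem}[Girth]\label{T:Girth}
Let $m\in\{2,3,4,6\}$. If $m_{a,b}\geqslant m$, then $\Gamma_{a,b}(A)$ has no cycle with fewer than $2m$ edges.
\end{theorem}

\subsection{Mapping to a building}
Fix $i=(s,\xi)\in I$. Add to $S$ an element $o$, with $m_{o,s}=\infty$ and $m_{o,t}=2$ for $t\neq s$. The new Artin-Tits group is
$$\widehat A=A*_{A_{S\setminus s}}(A_{S\setminus s}\times\langle\sigma_o\rangle).$$
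The set $\Xi$ is unchanged, and the new index $o_i=(o,\xi)$ is adjacent to $i$ only. Let $\widehat N$ and $\widehat R$ be the corresponding group and ring; we have $R\subset\widehat R$. Put $F_i=\chi_{o_i,0}\in\widehat R$. It is fixed by $A_{S\setminus s}$.

\begin{lemma}[Detection]\label{L:Detect}
If $g\in A$ and $gF_i\in\mathbb QF_i$, then $g\in A_{S\setminus s}$.
\end{lemma}
\begin{proof}
Both $\sigma_oF_i$ and $\sigma_ogF_i$ are multiples of $\chi_{o_i,-1}$. By Theorem \ref{T:Connected} for $\widehat A$, some path from $\sigma_o$ to $\sigma_og$ consists of elements $h$ with $hF_i\in\widehat R_{\leqslant-1}$. Such a path avoids $A$, because the action of $A$ preserves the coefficient of $\alpha_{o_i}$ in the degree of the layer $0$. But if $g\notin A_{S\setminus s}$, the vertex $A$ of the Bass-Serre tree of right cosets separates the edges $A_{S\setminus s}\sigma_o$ and $A_{S\setminus s}\sigma_og$. Then every path from $\sigma_o$ to $\sigma_og$ meets $A$.
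\end{proof}

Fix an embedding of $R$ in $\mathbb C$. Let $\mathbf G$ be the complex Kac-Moody group of $\mathfrak g$, generated by subgroups $\mathrm{SL}_2^{(j)}$, $j\in I$. It acts on all integrable modules, and it has a Tits system with Weyl group $\widetilde W$ and Borel subgroup $\mathbf B$ \cite{KP}. The chambers of its building are the cosets $\gamma\mathbf B$. The \emph{$i$-vertex} of $\gamma\mathbf B$ is $\gamma\mathbf P_i$, where $\mathbf P_i=\mathbf B\widetilde W_{I\setminus i}\mathbf B$.

\begin{proposition}\label{P:Building}
To each word in the $\sigma_s^{\pm1}$ one can associate a chamber, so that:
\begin{itemize}
\item[(i)] the empty word gives $\mathbf B$, and appending $\sigma_t^{\pm1}$ on the right moves the chamber within a residue of type $I_t$;
\item[(ii)] for $i\in I_s$, the chambers of two words representing $g$ and $g'$ have the same $i$-vertex if and only if $gA_{S\setminus s}=g'A_{S\setminus s}$.
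\end{itemize}
\end{proposition}
\begin{proof}
The root spaces of the enlarged algebra whose root is $\alpha_{o_i}$ plus a combination of the $\alpha_j$, $j\in I$, span an integrable $\mathfrak g$-module. Let $M_i$ be its graded dual. Write the layer $0$ as $vu$, with $u\in N$ and $v$ in the kernel of $\widehat N\to N$. Evaluation on $\log v$ identifies $M_i\otimes R$ with a subspace of $\widehat R$. The function $F_i$ becomes a vector of $M_i$ which is killed by all the $e_j$, and has weight $2\delta_{ij}$ on $\alpha_j^\vee$. So the stabilizer of the line $\mathbb CF_i$ in $\mathbf G$ is $\mathbf P_i$.

For $j\in I$, the map $\Sigma_{s_j}^{-1}$ replaces $v$ by the conjugate of $\dot s_j^{-1}(v)$ by $x_j(\chi_{j,-1})$. Hence $\sigma_j$ acts on $M_i\otimes R$ by its action on $R$, followed by an element of $\mathrm{SL}_2^{(j)}(R)$ which does not depend on $i$. Composing, we associate to a word representing $g$ an element $\gamma\in\mathbf G$ with $gF_i=\gamma F_i$ for all $i$. Appending $\sigma_t^{\pm1}$ multiplies $\gamma$ on the right by elements of the groups $\mathrm{SL}_2^{(j)}$, $j\in I_t$. We take the chamber $\gamma\mathbf B$; this gives (i).

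Two words give the same $i$-vertex if and only if $gF_i$ and $g'F_i$ are proportional over the fraction field of $R$. This means that $g^{-1}g'F_i=\varphi F_i$, where necessarily $\varphi\in R$. Exchanging $g$ and $g'$ shows that $\varphi$ is a unit of $R$, hence a constant. Now (ii) follows from Lemma \ref{L:Detect}.
\end{proof}

\begin{lemma}\label{L:Sturm}
If $3\leqslant m_{a,b}<\infty$, every cycle of $\Gamma_{a,b}(A)$ has at least $m_{a,b}+3$ edges.
\end{lemma}
\begin{proof}
Let $\omega_i$ be the fundamental weights and put $\eta_i(w)=\omega_i-w\omega_i$ for $w\in\widetilde W$. This is a non-negative combination of simple roots, which depends only on $w\widetilde W_{I\setminus i}$. Since $\alpha_i-2\omega_i+\sum_jn_{ij}\omega_j$ is $\widetilde W$-invariant, we have
\begin{equation}\label{E:Eta}
\eta_i(w)+\eta_i(ws_i)=\alpha_i+\sum_jn_{ij}\eta_j(w).
\end{equation}
For a chamber $\mathcal C$ at Weyl distance $w$ from $\mathbf B$, put $\eta_i(\mathcal C)=\eta_i(w)$. It depends only on the $i$-vertex of $\mathcal C$.

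Let $\{s,t\}=\{a,b\}$ and $i\in I_s$. Let $\mathcal C$ and $\mathcal C'$ be chambers in a residue of type $J=I\setminus I_t$, with distinct $i$-vertices. Let $w_0$ be the Weyl distance from $\mathbf B$ to its projection on this residue. A chamber of the residue at Weyl distance $u\in\widetilde W_J$ from the projection has $\eta_i=\eta_i(w_0)+w_0\eta_i(u)$. Here $w_0$ sends the $\alpha_j$, $j\in J$, to positive roots, and $\eta_i(u)\geqslant\alpha_i$ unless the chamber has the same $i$-vertex as the projection. This exception occurs for at most one of $\mathcal C$ and $\mathcal C'$. So (\ref{E:Eta}) gives, coefficient by coefficient,
\begin{equation}\label{E:Convex}
\eta_i(\mathcal C)+\eta_i(\mathcal C')\geqslant\eta_i(w_0)+\eta_i(w_0s_i)\geqslant\alpha_i+\sum_{j\in I_t}n_{ij}\eta_j(\mathcal C).
\end{equation}

Consider now a cycle $v_0,v_1,\ldots,v_{2k}=v_0$, with $v_0=A_{S\setminus a}$ and $v_1=A_{S\setminus b}$. By Proposition \ref{P:Building}, its edges give chambers $\mathcal C_0=\mathbf B,\mathcal C_1,\ldots,\mathcal C_{2k-1}$, where $\mathcal C_r$ corresponds to $[v_r,v_{r+1}]$. If $v_r$ has type $t$ and $1\leqslant r<2k$, then $\mathcal C_{r-1}$ and $\mathcal C_r$ lie in a residue of type $I\setminus I_t$, and they have distinct $i$-vertices for every $i\in I_s$. Let $d_r\geqslant0$ be the sum of the coefficients of the $\alpha_l$, $l\in I_a$, in $\sum_{j\in I_t}p_j\eta_j(\mathcal C)$, where $t$ is the type of $v_r$ and $\mathcal C$ is the chamber of either edge at $v_r$. We multiply (\ref{E:Convex}) by $p_i$ and sum over $i\in I_s$. By (\ref{E:Perron}),
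$$d_{r-1}+d_{r+1}\geqslant2\cos(\pi/m_{a,b})\,d_r\qquad(1\leqslant r<2k),$$
and the inequality is strict for $r$ odd.

The chambers $\mathcal C_0$ and $\mathcal C_{2k-1}$ lie in the residue of type $I\setminus I_a$ of $\mathbf B$. So $d_0=d_1=d_{2k-1}=0$, and then $d_2>0$. Put $n=2k-2$ and $\phi_r=\sin((r-1)\pi/n)$. Multiplying the inequalities by $\phi_r$ and summing over $2\leqslant r\leqslant n$, we get
$$\cos(\pi/n)\sum_r\phi_rd_r\geqslant\cos(\pi/m_{a,b})\sum_r\phi_rd_r,$$
where the sum is positive. Hence $n\geqslant m_{a,b}\geqslant3$. The index $r=3$ therefore occurs, the inequality is strict, and $n>m_{a,b}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Girth}}
Cycles have even length. So the case $m=2$ is clear, and the cases $m=3$ and $m=4$ follow from Lemma \ref{L:Sturm}. Assume that $6\leqslant m_{a,b}<\infty$. Let $D$ be the subgraph formed by the edges $gA_0$ with $g\in A_{\{a,b\}}$. It is isomorphic to $\Gamma_{a,b}(A_{\{a,b\}})$, whose girth is $2m_{a,b}\geqslant12$ \cite[Lemma 6]{AS}. The group $A$ is the quotient of $A_{S\setminus a}*_{A_0}A_{S\setminus b}$ by the braid relation between $\sigma_a$ and $\sigma_b$. So $\Gamma_{a,b}(A)$ becomes simply connected when all cycles in translates of $D$ are filled.

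\begin{claim}\label{C:Piece}
Two translates of $D$ which share a non-backtracking path with three edges are equal.
\end{claim}
\begin{proof}
We may assume that the translates are $D$ and $hD$ with $h\in A_0$, and that the middle edge is~$A_0$. One of the two other edges gives $h\sigma_a^nA_0=\sigma_a^{n'}A_0$, with $n,n'\neq0$. Let $c\notin\{a,b\}$ with $m_{a,c}\geqslant3$. In $\Gamma_{a,c}(A)$, both $A_{S\setminus c}$ and $hA_{S\setminus c}$ are adjacent to the distinct vertices $A_{S\setminus a}$ and $\sigma_a^{n'}A_{S\setminus a}$. This graph has no 4-cycle, so $h\in A_{S\setminus c}$. As this holds for all such $c$, the element $h$ commutes with $\sigma_a$. Similarly it commutes with $\sigma_b$, and so $hD=D$.
\end{proof}

We conclude with the usual argument of graphical small cancellation theory --see \cite[Section~1]{Gruber}. Given an embedded cycle, choose a disc diagram for it in which the boundary of each face maps to a translate of $D$. Take it with the least number of faces, and then of edges. The boundary of each face is then an immersed closed path, so it has at least 12 edges. Each interior arc has at most two edges: otherwise, by Claim \ref{C:Piece}, the faces on both sides would map to the same translate and could be merged.

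If there is only one face, we are done. Otherwise the diagram satisfies the condition $C(6)$. Greendlinger's lemma \cite[Theorem V.4.3]{LS} gives faces which meet the boundary in a single arc and have $\iota\leqslant3$ interior arcs, such that the numbers $4-\iota$ add up to at least 6. Each of these faces has at least $12-2\iota\geqslant3(4-\iota)$ edges on the boundary. So the cycle has at least 18 edges.\hfill$\Box$

\section{Proof of Theorem A}\label{S:Proofs}

\begin{theorem}\label{T:Complex}
If $S$ is not 3-spherical, then $A$ acts on a CAT(0) 2-complex whose vertex stabilizers are proper parabolic subgroups.
\end{theorem}
\begin{proof}
If some label $m_{a,b}$ is infinite, take the tree $\Gamma_{a,b}(A)$. Otherwise there is a triple $\{a,b,c\}$ with $\frac1{m_{a,b}}+\frac1{m_{a,c}}+\frac1{m_{b,c}}\leqslant1$. Up to permutation, its labels are bounded below by one of the triples $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. Denote these lower bounds by $m'_{a,b}$, $m'_{a,c}$ and $m'_{b,c}$.

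Let $X$ be the complex whose vertices are the cosets of $A_{S\setminus a}$, $A_{S\setminus b}$ and $A_{S\setminus c}$, and whose triangles are the triples $\{gA_{S\setminus a},gA_{S\setminus b},gA_{S\setminus c}\}$. Each defining relation of $A$ involves only two generators. So $A$ is the colimit of the corresponding triangle of groups, and $X$ is simply connected \cite[II.12]{BH}. We make each triangle euclidean, with angle $\pi/m'_{a,b}$ at the vertex of type $c$, and similarly at the other two. The link of a vertex of type $c$ is $\Gamma_{a,b}(A_{S\setminus c})$. By Theorem \ref{T:Girth}, its cycles have length at least $2\pi$, and the same holds for the other types. Hence $X$ is CAT(0).
\end{proof}

\begin{proof}[Proof of Theorem A]
The condition is necessary, because $\FJ$ is closed under subgroups. For the converse we argue by induction on the cardinality of $S$. If $S$ is 3-spherical, then $A$ is a direct product of irreducible 3-spherical standard parabolic subgroups, so $A\in\FJ$. Otherwise, the proper parabolic subgroups are in $\FJ$ by induction, and we conclude with Theorems \ref{T:Complex} and \ref{T:Criterion}.
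\end{proof}

\begin{proof}[Proof of Corollary B]
The hypothesis says that every 3-spherical subset is spherical, so Theorems~A and \ref{T:FJ}(i) apply. An irreducible subset with at least three elements contains an irreducible triple. So in case (ii), irreducible 3-spherical subsets have at most two elements, and the hypothesis holds. Case (i) is contained in case (ii). So is case (iii), because each of the irreducible spherical triples $A_3$, $B_3$ and $H_3$ has a label equal to 3.
\end{proof}

\end{document}
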